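\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\PP{{\mathbb P}}
\newcommand\DD{{\mathbb D}}
\newcommand\OO{{\mathcal O}}
\newcommand\LL{{\mathcal L}}
\newcommand\MM{{\mathcal M}}
\newcommand\NN{{\mathcal N}}
\newcommand\bM{{\mathbf M}}
\newcommand\gal{{\mathrm{Gal}}}
\newcommand\End{{\mathrm{End}}}
\newcommand\eps\varepsilon

\title{Serre's Uniformity Problem in the Split Cartan Case\\ for $K$-Curves and Quaternionic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_0^D(N)^*$ be the full Atkin--Lehner quotient of the Shimura curve of discriminant $D\ge1$ and level $N$. Suppose that it has a point of degree $d$ which is neither a cusp nor a CM point, and that $p^2\mid N$ for some prime $p\ge 2d$. We prove that $D$ and all the prime factors of $N$ are at most $(2d)^c$, with $c$ absolute. The case $D=d=1$, $N=p^2$ is the theorem of Bilu and Parent. Thus the split Cartan case of Serre's problem has a single bound, polynomial in $[K:\Q]$, for all elliptic curves and all quaternionic abelian surfaces which are isogenous to their conjugates over a number field $K$.

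\medskip\noindent
Mathematics Subject Classification 11G18 (primary), 11G05, 11G10, 11G50 (secondary).
\end{abstract}

\section{Introduction}

Let $B$ be an indefinite quaternion algebra over $\Q$ of discriminant $D\ge 1$, and $\OO\subset B$ an Eichler order of level $N$. Put $L=DN$. The quotient of the upper half-plane by the norm-one units of $\OO$, completed by cusps when $D=1$, has a canonical model $X_0^D(N)$ over $\Q$. A non-cuspidal point $P$, represented by $\tau_P$, corresponds to the abelian surface $A_P=\C^2/\OO\binom{\tau_P}{1}$ with its action of $\OO$. For algebraic $P$ we denote by $h(P)$ the stable Faltings height of $A_P$.

Each prime $q\mid L$ gives an Atkin--Lehner involution $w_q$. We write $w$ for their product and $X_0^D(N)^*$ for the quotient by the group they generate. A point is \textsl{exceptional} if it is neither a cusp nor a CM point. Let $\nu(P,Q)$ be the least reduced norm of an $\alpha\in\OO$ with $\alpha\tau_Q=\tau_P$, and put $\nu(P,Q)=\infty$ if there is none. Our first result is a height bound.

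\begin{theorem}\label{th1}
For every $\eps\in(0,1)$ there exist $\eta\in(0,\eps)$ and $L_0$ with the following property. Let $N$ be squarefree and $L\ge L_0$. Let $P\in X_0^D(N)(\bar\Q)$ be exceptional, and let $\Sigma$ be its orbit under $\gal(\bar\Q/\Q)\times W$, where $W$ is any group of Atkin--Lehner involutions. If
\begin{equation}\label{ehyp}
\#\Sigma\le L^\eta\qquad\text{and}\qquad
\sum_{Q\in\Sigma}\Bigl(\frac1{\nu(P,Q)}-\frac1{\nu(P,wQ)}\Bigr)\ge L^{-\eta},
\end{equation}
then $h(P)\le L^\eps$.
\end{theorem}

The second condition is a quantitative form of $w\Sigma\ne\Sigma$. No integrality is assumed. The proof is given in Section~\ref{sth1}, and its ingredients in Sections~\ref{sshi} and~\ref{saux}.

The application concerns Galois representations. Serre~\cite{Se} asked whether the primes at which the mod $p$ representation of a non-CM elliptic curve over $\Q$ is not surjective are bounded independently of the curve. Bilu and Parent~\cite{BP} excluded, for large $p$, the normalizer of a split Cartan subgroup: the curve $X_{\mathrm{split}}(p)\cong X_0^1(p^2)^*$ has no exceptional rational point. We let the degree, the quaternion algebra and the rest of the level vary at the same time.

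\begin{theorem}\label{th2}
There is an absolute constant $c$ with the following property. Suppose that $X_0^D(N)^*$ has an exceptional point of degree $d$ over $\Q$, and that $p^2\mid N$ for some prime $p\ge2d$. Then $D$ and all the prime factors of $N$ are at most $(2d)^c$.
\end{theorem}

To restate this, let $[K:\Q]=d$. Consider a non-CM elliptic curve over $\bar\Q$ which is isogenous to its conjugates over $K$ (a \textsl{$K$-curve}), or a non-CM abelian surface with an action of $B$ which has the same property. It has projective mod $p$ representations of $\gal(\bar\Q/K)$. If the image lies in the normalizer of a split Cartan subgroup, one gets a $K$-point on some $X_0^D(Mp^2)^*$; see~\cite{El} and Section~\ref{sth2}. Hence $p\le(2d)^c$, whatever $D$ and $M$ are. The degree of a field of definition of the curve or surface itself is not assumed to be bounded.

Elkies~\cite{El} conjectured that $X_0^1(N)^*$ has no exceptional rational point for large $N$. With $d=1$, the next statement contains this conjecture for non-squarefree levels, as well as its analogue for all the Shimura curves together.

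\begin{corollary}\label{cor}
Fix $d$. Only finitely many pairs $(D,N)$, with $N$ divisible by the square of a prime $p\ge2d$, are such that $X_0^D(N)^*$ has an exceptional point of degree $d$.
\end{corollary}

Let us compare this with earlier results. The theorem of~\cite{BP} was extended to all $p\ge11$ in~\cite{BPR,BDMTV}. Le Fourn~\cite{LF} treated $\Q$-curves over a fixed imaginary quadratic field. Hashimoto, Keller and Le Fourn~\cite{HKL} proved integrality statements for rational points of $X_0^1(N)^*$ with $N$ not squarefree. Arai and Momose~\cite{AM} studied $X_0^D(p)$ for fixed $D$ over suitable fixed fields.

For elliptic curves defined over fields of degree $d$, Turcas~\cite{Tu} deduces from the Bombieri--Lang conjecture a bound depending only on $d$, in all the cases of Serre's problem. He also reports \cite[\S1.4]{Tu} an announcement by Alp\"oge, consisting of statements without proofs, of that conjecture and of a bound $O(d^4)$ for such curves. For $D=1$ and $N=p^2$ the announced bound would be better than ours. As stated, it covers neither quaternionic surfaces nor $K$-curves with fields of definition of unbounded degree. We use none of these statements.

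The idea of bounding heights by combining the winding quotient with Mumford's inequality~\cite{Mu1} is due to Parent~\cite{Pa}, who applied it to quadratic points of $X_0(p)$. Opposing a height bound to a Masser--W\"ustholz estimate is the strategy of~\cite{BP}. Our main step, Proposition~\ref{pmain}, says that two exceptional points cannot be congruent modulo a large ideal. It is an arithmetic counterpart of the multiplicity bounds of Hwang and To, as used by Bakker and Tsimerman~\cite{BT}. Its proof is a Runge-type construction on an \'etale covering; for the use of such coverings in Diophantine approximation compare~\cite{MR}.

We do not settle the non-split Cartan case, nor Elkies' conjecture for squarefree level. There all the relevant $L$-functions have sign $-1$, and our method gives nothing. We have not computed $c$, and the proof makes it very large.

\paragraph{Convention}
Implied constants are absolute, except that ``$L$ large'' may depend on $\eps$. Absolute values extend the usual ones of $\Q$. The symbol $\sum_v$ is a sum over the places of a sufficiently large number field $F$, with weights $[F_v:\Q_v]/[F:\Q]$.

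\section{Shimura Curves of Squarefree Level}\label{sshi}

Except in Section~\ref{sth2}, the level $N$ is squarefree, $L\ge3$ and $X=X_0^D(N)$. Let $\omega$ be the number of prime factors of $L$. The $\Q$-line bundle $\LL$ of modular forms of weight $2$ has degree
$$V=\frac16\prod_{q\mid D}(q-1)\prod_{q\mid N}(q+1).$$
We have $2^\omega=L^{o(1)}$ and $V=L^{1+o(1)}$.

Fix $\mu\in\OO$ with $\mu^2=-L$. The trace dual of $\OO$ is $\mu^{-1}\OO$, so one of the forms $\pm\mathrm{Trd}(\mu^{-1}a\bar b)$ is a principal polarization of every $A_P$. Its Rosati involution $a\mapsto\mu^{-1}\bar a\mu$ is of orthogonal type. If $D=1$ then $A_P$ is a product of two $N$-isogenous elliptic curves, and we choose $\mu$ so as to get the product polarization. For exceptional $P$ we have $\End(A_P)=\OO$.

For $\ell\in\{3,5\}$ let $X_\ell\to X$ be the Galois covering over $\bar\Q$, of bounded degree, defined by the norm-one units in $1+\ell\OO$. Let $Y_\ell$ be its non-cuspidal part. Over $Y_\ell$ the group $A_P[\ell]$ has a symplectic basis in which $\OO$ acts by constant matrices.

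\begin{lemma}\label{linj}
An exceptional point of $Y_\ell$ is determined by its polarized surface and its basis of $\ell$-torsion.
\end{lemma}

\begin{proof}
An isomorphism between the data of two such points induces an automorphism of $\OO$. This automorphism preserves the positive definite Rosati form and is trivial modulo $\ell$. By Minkowski's lemma it is trivial, so the isomorphism is $\OO$-linear.
\end{proof}

At a place $v$ above a prime $q\ne\ell$, the curve $X_\ell$ has a regular semistable model over $\Z_q^{\mathrm{nr}}$, and the abelian surface extends to it away from the cusps \cite{DR,BC,Bu}. The model is smooth if $q\nmid L$. If $q\mid N$, its fiber has two components crossing at the supersingular points. If $q\mid D$, the dual graph is a quotient of the Bruhat--Tits tree.

For $P\in Y_\ell(\C_v)$ we define an open disc $\DD_P=\{|t|<1\}$ with $t(P)=0$. If $P$ reduces to a smooth non-cuspidal point, it is the residue disc. If $P$ reduces to a node $xy=q$, or to a cusp with parameter $x$, we take $t=x/x(P)-1$. For $Q\ne P$ put
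$$\delta_v(P,Q)=-\log|t(Q)|_v\quad\text{if }Q\in\DD_P,\qquad \delta_v(P,Q)=0\quad\text{otherwise}.$$
For $v\mid\infty$ put $\delta_v(P,Q)=\log^+(1/\mathrm{dist}(P,Q))$, with the hyperbolic distance on $Y_\ell$.

Let $\xi=\LL/V$. For points of $X$ we denote by $\langle P,Q\rangle$ the N\'eron--Tate pairing of $P-\xi$ and $Q-\xi$, normalized as minus the arithmetic intersection number. The following estimates are proved in the Appendix.

\begin{proposition}\label{pnt}
Let $P,Q\in X(\bar\Q)$ be exceptional, and $H=\max\{h(P),h(Q),\log^2L\}$. Put
$$\mathcal E=\frac H{\sqrt L}+\log L+\max\sum_{v\nmid\ell}\delta_v(P',Q'),$$
the maximum being over $\ell$ and over distinct $P',Q'\in Y_\ell$ above $P,Q$. Then
$$-O(\mathcal E)\le\langle P,Q\rangle\le O(H/V)\quad\text{if }P\ne Q,\qquad
\langle P,Q\rangle\ge h(P)-O(\mathcal E)\quad\text{if }P=Q.$$
\end{proposition}

Let $T(n)$ be the correspondence $\tau\mapsto\sum\alpha\tau$, where $\alpha$ runs over the elements of $\OO$ of norm $n$ modulo left multiplication by norm-one units. It is defined over $\Q$, commutes with $w$, and multiplies $\xi$ by $\deg T(n)$. Rationality enters our argument through the next statement.

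\begin{proposition}\label{phecke}
We have $\deg T(n)\le2^\omega\sum_{m\mid n}m$. If $\Sigma$ is a $\Q$-rational divisor on $X$, and $R,R'>0$ satisfy $RR'=L/4\pi^2$, then for every $P\in X(\bar\Q)$
\begin{equation}\label{erel}
\sum_{n\ge1}\frac{e^{-n/R}}n\langle P,T(n)\Sigma\rangle=\sum_{n\ge1}\frac{e^{-n/R'}}n\langle P,T(n)w\Sigma\rangle .
\end{equation}
\end{proposition}

\begin{proof}
The series $Z(s)=\sum T(n)n^{-s}$ has an Euler product. With $u=q^{-s}$, the factor at $q$ is $(1-T(q)u+qu^2)^{-1}$ if $q\nmid L$, and $(1-w_qu)^{-1}$ if $q\mid D$.

Let $q\mid N$. An element of $\OO\otimes\Z_q$ of non-zero norm is a power of a generator of the radical times a matrix with a unit diagonal entry. The latter lies in the double coset of $1$, $\mathrm{diag}(1,q^k)$ or $\mathrm{diag}(q^k,1)$. With $U_q'=w_qU_qw_q$, the factor is therefore
\begin{equation}\label{eeuler}
\frac1{1-w_qu}\Bigl(\frac1{1-U_qu}+\frac1{1-U_q'u}-1\Bigr).
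\end{equation}
Taking degrees gives the first assertion. On $q$-new forms $U_q=U'_q=-w_q$, and (\ref{eeuler}) equals $(1+w_qu)^{-1}$. On $q$-old forms with eigenvalue $a_q$, both operators are roots of $x^2-a_qx+q$, and $U_q+U_q'=a_q+(q-1)w_q$. There (\ref{eeuler}) equals $(1+qw_qu)/(1-a_qu+qu^2)$.

The Jacobian $J$ of $X$ is $\Q$-isogenous to the $D$-new part of $J_0(L)$, compatibly with the Hecke operators~\cite{Ri}. Decompose $J(\Q)\otimes\C$ under the $T(q)$ with $q\nmid L$ and the $w_q$. A non-zero eigenspace belongs to a newform $f$ of level $DN'$, with $N'\mid N$, and on it
$$Z(s)=L(f,s)\prod_{q\mid N/N'}(1+w_qq^{1-s}).$$
Here $w_q=a_q(f)$ for $q\mid D$, and $w_q=-a_q(f)$ for $q\mid N'$. Since $D$ has an even number of prime factors, $(\sqrt L/2\pi)^s\Gamma(s)Z(s)$ is multiplied by $-w$ under $s\mapsto2-s$. Splitting its Mellin integral gives
$$Z(1)=\sum_n\frac{T(n)}n\bigl(e^{-n/R}-we^{-n/R'}\bigr).$$
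By Kolyvagin--Logachev and Kato \cite[Corollary~14.3]{Ka}, the abelian variety of $f$ has finitely many rational points if $L(f,1)\ne0$. Hence $Z(1)=0$ on every non-zero eigenspace. Apply this to $\Sigma-(\deg\Sigma)\xi$.
\end{proof}

\section{An Auxiliary Function}\label{saux}

\begin{proposition}\label{pmain}
There is an absolute constant $c_1\ge2$ with the following property. Let $\Lambda\ge2$ be an integer with $\log L\le\Lambda\le L^{1/c_1}$. Let $P,Q\in Y_\ell(\bar\Q)$ be distinct exceptional points, and $H=\max\{1,h(P),h(Q)\}$. Then
$$\sum_{v\nmid\ell}\delta_v(P,Q)\ll H/\Lambda+\Lambda^{c_1}.$$
\end{proposition}

To keep the error term independent of $L$, we view $(P,Q)$ as a point close to the diagonal in the square of a fixed moduli space. The congruences between $A_P$ and $A_Q$ are $\OO$-linear. In a covering of level $n$ the point can therefore approach only a small proportion of the divisors above the diagonal, and we construct a function vanishing to high order along these.

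\subsection*{The ambient variety}

If $D>1$, let $U$ be the Siegel threefold of full level $\ell$, and $\bar U$ a smooth projective toroidal compactification over $\Z[\zeta_\ell,1/\ell]$ with simple normal crossings boundary~\cite{FC}. If $D=1$, let $U=Y(\ell)^2$ and $\bar U=X(\ell)^2$. In both cases the integral models of $X_\ell$ map to $\bar U$. Let $\partial_v\ge0$ be a Weil function of the boundary. We use two classical facts.
\begin{itemize}
\item[(F)] A Weil height of $\bar U$, at a point of $U$, is $\ll\max\{1,h\}$, where $h$ is the Faltings height \cite[V.4]{FC}.
\item[(M)] For $v\mid\infty$, the invariant metric of $U$ and a smooth metric on the logarithmic tangent bundle of $\bar U$ agree up to a factor $(2+\partial_v)^{O(1)}$ \cite[\S3]{Mu2}.
\end{itemize}

Blow up in $\bar U\times\bar U$ the square of each boundary component. Let $t_j$ be local coordinates on $\bar U$, the boundary being $t_1\cdots t_b=0$. Near the strict transform of the diagonal, the blow-up is smooth with coordinates $t_j$ and
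$$s_j=t'_j/t_j-1\quad(j\le b),\qquad s_j=t_j'-t_j\quad(j>b).$$
Blow up this strict transform $\{s_j=0\}$ in turn. Call the result $\Pi$, the last exceptional divisor $E$, and the preimage of $U\times U$ by the name $\Pi^\circ$. Near $E$, the divisor $E$ and the boundary $\Pi\setminus\Pi^\circ$ together have simple normal crossings. Over $\Pi^\circ$ we have two abelian surfaces $A,A'$.

Fix a very ample $\MM$ on $\Pi$ with $\MM(-E)$ very ample, and put $\NN=\MM^2(-E)$. Let $x_0,\dots,x_a$ span $H^0(\MM)$, and let the linear forms $g_j$ span $H^0(\MM(-E))$. Taking $\MM$ ample enough, we may assume that each chart $\{x_i\ne0\}$ either misses $E$ or has \'etale coordinates which include equations of $E$ and of the boundary components. Put
$$\lambda_v=\log\max|x_i|_v-\log\max|g_j|_v .$$
These data depend only on $\ell$ and on whether $D=1$.

The map $Q'\mapsto(P,Q')$ lifts to a morphism $Y_\ell\to\Pi^\circ$ sending $P$ into $E$. Let $z$ be the image of $Q$. By Lemma~\ref{linj} we have $z\notin E$, and by (F) the Weil height of $z$ is $O(H)$.

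\begin{lemma}\label{ldisc}
There are $\beta_v\ge0$ with $\sum_v\beta_v\ll\log2H$ such that the following holds. Let $v\nmid\ell$ and $\delta_v(P,Q)>\beta_v$. Let $\DD_v$ be the closed Berkovich disc $|t|\le|t(Q)|$ if $v$ is finite, and a shortest geodesic from $P$ to $Q$ otherwise. Then $\lambda_v\ge\delta_v(P,Q)-\beta_v$ on the image of $\DD_v$.
\end{lemma}

\begin{proof}
For finite $v$, the $t_j$ restrict to power series in $t$ with integral coefficients. For $j\le b$ they have no zero in $\DD_P$, so they are constants times units. Hence $|s_j|\le|t|$ for all $j$. We take for $\beta_v$ a bound for the difference between $\lambda_v$ and the Weil function of the integral model.

For infinite $v$, it follows from (M) that $|s_j|\le(2+\partial_v(P))^{O(1)}\mathrm{dist}(P,Q')$ as long as the right side is at most $1$. So we may take $\beta_v\ll\log(2+\partial_v(P))$. Now use (F) and the concavity of the logarithm.
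\end{proof}

\subsection*{Small objects}

In the rest of this section, a number is \textsl{small} if it is at most $\Lambda^{O(1)}$. The exponent will be increased a bounded number of times, independently of $c_1$. We choose $c_1$ at the end, so large that $V$ is not small.

A polynomial in a bounded number of variables is \textsl{small} if its degree, the logarithmic height of its coefficients and the degree of the field they generate are small. A projective variety is small if its Chow form is, and a rational function is small if its graph is.

In a bounded number of variables the bounds of elimination theory are polynomial. We use them as follows; see \cite{BM} for degrees and \cite{BGS,KPS} for heights.
\begin{itemize}
\item[(E1)] Components of intersections and of projections of small varieties are small. The ideal of a small variety has small generators. The Nullstellensatz for small polynomials holds with a small exponent and small cofactors.
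\item[(E2)] If an ideal $I$ is generated in small degree, then its regularity and the coefficients of its Hilbert polynomial are small. For a variable $y$ we have $I:y^\infty=I:y^K$ with $K$ small.
\item[(E3)] A linear system of small size, with coefficients of small height in a field of small degree, has a basis of solutions of small height (Cramer's rule).
\end{itemize}

\subsection*{A covering}

Let $n\nmid2\ell L$ be a prime. Let $\Pi_n^\circ\to\Pi^\circ$ be the finite \'etale covering which classifies symplectic bases of $A[n]$ and $A'[n]$, and $\Pi_n$ the normalization of $\Pi$ in it. As $Y_\ell$ is connected, $z$ has a lift $z_n$ such that $\OO$ acts in both bases by the same homomorphism $\iota_0:\OO\to M_4(\F_n)$.

At any point of $\Pi_n^\circ$, the two bases turn $\iota_0$ into actions of $\OO$ on $A[n]$ and on $A'[n]$. Above $E$ we have $A=A'$, and we call the point \textsl{matched} if these actions coincide. Let $E_n$ be the closure of the set of matched points.

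\begin{lemma}\label{lsep}
Let $n$ be small. There are a small $e\ge1$ and sections $f_0,\dots,f_a$ of $\MM^e$ on $\Pi_n$, with $f_i/x_i^e$ small, such that $f_i=x_i^e$ on $E_n$ and $f_i=0$ on the other components of the preimage of $E$.
\end{lemma}

\begin{proof}
If $O=\{x_i\ne0\}$ misses $E$, take $f_i=0$. Otherwise let $t_1\cdots t_b=0$ be the boundary in $O$, and let $O_n$ be the preimage of $O$ in $\Pi_n^\circ$.

Multiplication by $n$ is composed of $O(\log n)$ additions, so it is a small map. Hence $O_n$ is a small variety, finite and \'etale over $O\cap\Pi^\circ$. We embed it in an affine space of bounded dimension by taking general ratios of linear forms in the torsion coordinates and clearing their poles with small functions on $O$. By the Nullstellensatz there is a small regular function $u$ on $O_n$ which equals $1$ at the matched points and $0$ at the other points above $E$.

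It remains to remove the poles of $u$ along the boundary. The ramification indices there divide a small integer $m$. The expansion of $u$ along $t_j=0$ therefore involves only powers $t_j^{k/m}$ with $k\ge-K$, for some small $K$. Put
$$u'=\prod_{j=1}^b\prod_{k=1}^K\Bigl(1+\frac mk\,t_j\frac\partial{\partial t_j}\Bigr)u .$$
This operator kills all the negative powers, so $u'$ is regular on the normal variety $\Pi_n$ above $O$. The vector fields are tangent to $E$, and $u$ is locally constant above $E$, so $u'=u$ there. The degree and height of the $k$-th derivative of an algebraic function grow polynomially in $k$, so $u'$ is small. Take $f_i=x_i^eu'$, with $e$ larger than all the pole orders along the divisors $x_i=0$.
\end{proof}

In particular $E_n$ is open and closed in the preimage of $E$. We regard it as a Cartier divisor, equal to the pullback of $E$ near its support.

\subsection*{Monodromy}

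Let $Z\subset\Pi$ be a small irreducible subvariety of dimension $r\ge1$ containing $z$. Choose a finite map $\pi:Z\to\PP^r$ given by small sections of $\NN$. Choose a small reduced hypersurface $S$, of degree at least $3$, which contains the images of $Z\cap E$ and of the boundary, and outside which $\pi$ is \'etale. Choose a small line meeting $S$ in $\deg S$ distinct points.

Put $Z^\circ=\pi^{-1}(\PP^r\setminus S)$. Let $C^\circ\subset Z^\circ$ be the preimage of the line, and $C$ its smooth completion. Fix a small base point on $C^\circ$, and let $\mathsf H,\mathsf H'$ be the groups $H_1(\cdot,\Z)$ of the two surfaces there. By Zariski's theorem on line sections, $C^\circ$ is connected and has the same monodromy group $\Gamma\subset\mathrm{Sp}(\mathsf H)\times\mathrm{Sp}(\mathsf H')$ as $Z^\circ$. This group is trivial modulo $\ell$, hence neat. Its Zariski closure $\bM$ is therefore connected, and it is semisimple by \cite[4.2.9]{De}.

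Let $o\in C$ map to $E$. In a coordinate polydisc around its image, the part lying in $\Pi^\circ$ retracts onto its intersection with $E$. The equality $A=A'$ on $E$ thus extends to a flat symplectic isomorphism of the homology groups, respecting the level structures. Transport to the base point gives $\psi_o:\mathsf H\to\mathsf H'$. By (M), the two period points, compared through this isomorphism, are at distance at most
\begin{equation}\label{eper}
e^{-\lambda_\infty}(2+\partial_\infty)^{O(1)},
\end{equation}
which tends to $0$ at $o$.

\begin{lemma}\label{lhodge}
There are no unital homomorphisms $\iota:M_2(\C)\to\End\,\mathsf H_\C$ and $\iota':M_2(\C)\to\End\,\mathsf H'_\C$, taking transposes to symplectic adjoints, such that
\begin{equation}\label{ematch}
\psi_o\,m\,\iota\,m^{-1}\psi_o^{-1}=m'\iota'm'^{-1}
\end{equation}
for all $(m,m')\in\bM$.
\end{lemma}

\begin{proof}
We first show that $\psi_o$ is not $\Gamma$-invariant. If it were, its Hodge components would be flat and of constant Hodge norm, by the theorem of the fixed part \cite[4.1.2]{De}. By (\ref{eper}), those not of type $(0,0)$ would vanish. So $A$ and $A'$ would be isomorphic over $Z^\circ$, with their polarizations and level structures. The same would hold at $z$, contrary to Lemma~\ref{linj}.

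Now suppose that $\iota,\iota'$ exist, and identify $\mathsf H$ with $\mathsf H'$ by $\psi_o$. Then $\iota=\iota'$. We can write $\mathsf H_\C=\C^2\otimes\C^2$, with $\iota$ acting on the first factor; its centralizer in $\mathrm{Sp}_4$ is the group $\mathrm{SL}_2$ of the second factor. Let $\mathcal W$ be the algebra generated by all the $m\,\iota(M_2)m^{-1}$. Applying (\ref{ematch}) to products of two elements of $\bM$, we see that $m'^{-1}m$ centralizes $\mathcal W$ for every $(m,m')\in\bM$.

Assume that $\mathcal W\ne\iota(M_2)$. Then the connected centralizer of $\mathcal W$ in $\mathrm{Sp}_4$ has dimension at most $1$. The semisimple group $\bM$ normalizes it, and hence centralizes it. So $(m,m')\mapsto m'^{-1}m$ is a homomorphism from $\bM$ to a commutative group, and is trivial. This makes $\psi_o$ invariant, a contradiction.

Thus $\mathcal W=\iota(M_2)$. The group $\bM$ acts on it through $\mathrm{PO}_2$, hence trivially. Since $\psi_o$ is not invariant, one projection of $\bM$, say the first, is non-trivial, and so equals $\mathrm{SL}_2$. The invariants in $\End\,\mathsf H_\Q$ then form a quaternion algebra, which is a Hodge substructure at each point of $Z^\circ$.

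The Hodge cocharacter normalizes this algebra and has only two weights, so it is scalar on one of the two factors $\C^2$. If it were scalar on the second, the monodromy of $A$ would preserve a positive definite form and be finite. So it commutes with the quaternion algebra, and $A$ is a non-isotrivial family with quaternionic multiplication. This multiplication extends to the normalization of $Z\cap\Pi^\circ$, and above $z$ it is all of $\End(A_P)\otimes\Q$.

The projection of $Z$ to $\bar U$ is therefore the image of $X_\ell$. By Lemma~\ref{linj} this curve has degree $\gg V$. It is small by (E1), which contradicts the choice of $c_1$.
\end{proof}

\begin{lemma}\label{lsize}
For suitable bases and paths, $\Gamma$ has generators which, together with all the $\psi_o$, are integer matrices with entries of small logarithm.
\end{lemma}

\begin{proof}
By Liouville's inequality, the points of $S$ on our line and the image of the base point are at mutual distance at least $3\rho$, with $\log(1/\rho)$ small. The coordinates on $C$ are small algebraic functions. By the Schwarz lemma we can decrease $\rho$, keeping $\log(1/\rho)$ small, so that the branch at each $o$ stays in its polydisc above the disc of radius $\rho$. Above the complement of the discs of radius $\rho$ around the points of $S$, the function $\partial_\infty$ is small.

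The hyperbolic metric of the punctured line is $\ll|d\zeta|/\mathrm{dist}(\zeta,S)$. So the standard loops, made of segments and arcs of radius $\rho$, have small length. As $\deg\pi$ is small, $\pi_1(C^\circ)$ is generated by loops of small length, and the circle around each $o$ is reached by a path of small length.

Period maps increase distances by at most a bounded factor. In reduced bases, the periods at the base point are at small distance from $i\,1_2$. Together with (\ref{eper}), this shows that each of our symplectic matrices moves $i\,1_2$ by a small distance, which is the assertion.
\end{proof}

\begin{lemma}\label{lfew}
For every small integer $J\ge1$ there is a small prime $n\nmid2\ell L$ such that each irreducible subvariety $Z_n\subset\Pi_n$ with image $Z$ satisfies
$$Z_n\cdot E_n\cdot\NN^{r-1}\ll J^{-1}\,Z_n\cdot\MM^r .$$
\end{lemma}

\begin{proof}
By neatness, each generator of $\Gamma$ generates a group with connected Zariski closure. So there is a bounded list $\gamma_1,\dots,\gamma_s$ of generators such that the products $\gamma^{\mathbf j}=\gamma_1^{j_1}\cdots\gamma_s^{j_s}$ are dense in $\bM$.

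A quadratic polynomial in the entries of $\gamma^{\mathbf j}$ is, in each $j_i$, a non-degenerate linear recurrence of bounded order. Such a sequence is zero or has a bounded number of zeros~\cite{Sc}. By induction on $s$, a quadratic polynomial which is not zero on $\bM$ vanishes at $\gamma^{\mathbf j}$ for at most $c_2J^{s-1}$ values $\mathbf j\in[1,J]^s$, with $c_2$ absolute. We may assume that $J>c_2$.

Form the matrix whose rows, indexed by $\mathbf j\in[1,J]^s$, are the values at $\gamma^{\mathbf j}$ of the monomials of degree at most $2$. Any set of more than $c_2J^{s-1}$ rows spans the row space. Fix a basis among the rows. Imposing (\ref{ematch}) at the corresponding $\gamma^{\mathbf j}$ is equivalent to imposing it on $\bM$, because (\ref{ematch}) is quadratic in $(m,m')$.

For each $o$ we thus get a system of equations in $\iota,\iota'$, of bounded size and degree, with no complex solution by Lemma~\ref{lhodge}. By Lemma~\ref{lsize} and the arithmetic Nullstellensatz~\cite{KPS}, it has no solution over $\bar\F_n$ unless $n$ divides a certain non-zero integer of small logarithm. Multiply together these integers, the non-zero minors of our matrix, and $2\ell L$. The product has small logarithm, so some small prime $n$ does not divide it.

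The sheets of $Z_n$ above the base point form one $\Gamma$-orbit. Suppose that a proportion greater than $c_2/J$ of them tend to $E_n$ at some $o$. By averaging, there is a sheet more than $c_2J^{s-1}$ of whose translates by the $\gamma^{\mathbf j}$ do so. Its two actions $\iota,\iota'$ of $\OO/n\OO$ satisfy (\ref{ematch}) at these $\gamma^{\mathbf j}$. Ranks of sets of rows are preserved modulo $n$, so they satisfy it for all $\mathbf j\in[1,J]^s$. But $\OO\otimes\bar\F_n$, with the Rosati involution, is $M_2$ with transposition. This contradicts the choice of $n$.

Computing on the preimage of the line, we obtain
$$Z_n\cdot E_n\cdot\NN^{r-1}\le(c_2/J)\,Z_n\cdot E\cdot\NN^{r-1}.$$
Finally $Z_n\cdot E\cdot\NN^{r-1}\ll Z_n\cdot\MM^r$, because $\MM(-E)$ is ample and so is $\MM^k\otimes\NN^{-1}$ for a fixed $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pmain}]
Let $Z\ni z$ be small and irreducible, of dimension $r$. We show that either the proposition holds, or $z$ lies on a small subvariety of smaller dimension. Starting from $Z=\Pi$, this ends after at most six steps. If $r=0$ then $z$ has small height, so $\sum_v\max\{\lambda_v(z),0\}$ is small, and Lemma~\ref{ldisc} concludes. Assume that $r\ge1$.

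\textsl{Construction.} Take $n$ from Lemma~\ref{lfew} with $J=c_3\Lambda^6$, where $c_3$ is a large absolute constant. Take $Z_n$ through $z_n$. Adjoin roots $y_i=f_i^{1/e}$ of the sections of Lemma~\ref{lsep}. The points $(x:y)$ form a small variety $\Pi'\subset\PP^{2a+1}$, finite over $\Pi$. Let $Z'\subset\Pi'$ be an irreducible subvariety coming from $Z_n$, and $z'\in Z'$ a point coming from $z_n$. Let $E'$ be the part of the Cartier divisor $E|_{Z'}$ where $y\ne0$. By the projection formula,
$$E'\cdot\NN^{r-1}\ll J^{-1}\deg Z' .$$

Let $k$ be a small integer, large enough for (E2) to apply below, and put $m=\Lambda k$. The forms of degree $k$ modulo $I(Z')$ make up a space of dimension at least $k^r\deg Z'/(2\,r!)$. On the other hand,
$$h^0(mE',\MM^k)\le\sum_{0\le j<m}h^0\bigl(E',\MM^k(-jE)\bigr)\le m\,h^0(E',\NN^m)\le2m^r\,E'\cdot\NN^{r-1}.$$
The second inequality holds because $\MM^{m+j-k}\otimes\MM(-E)^{m-j}$ is globally generated. The third is (E2) for $E'$ in the embedding by $\NN$.

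As $r\le6$, the choice of $J$ gives a form $F\notin I(Z')$ of degree $k$ vanishing on $mE'$. By (E2), there is a small $K$ with
\begin{equation}\label{eideal}
y_i^KF\in(g_0,g_1,\dots)^m+I(Z')\qquad(0\le i\le a).
\end{equation}
These are linear conditions on $F$ and the cofactors, so by (E3) we may take all of them small. If $F(z')=0$, the image of a component of $Z'\cap\{F=0\}$ is the required smaller subvariety. Assume that $F(z')\ne0$.

\textsl{Local estimates.} Below, $\kappa_v\ge0$ denote numbers with $\sum_v\kappa_v$ small, which we enlarge when needed. At each place we normalize $\max|x_i|_v=1$. Call $v\nmid\ell$ \textsl{near} if $\delta_v(P,Q)>\beta_v+\kappa_v$. Put $\phi=\max|f_i|_v$. We claim that at a near place $\phi(z_n)\ge1$ if $v$ is finite, and $\phi(z_n)>1/2$ otherwise.

Pull back $\Pi_n^\circ$ to $\DD_v$, and take the connected component containing $z_n$. On it $\OO$ acts by $\iota_0$ in both bases. It contains a point above $P$, which is therefore matched and has $\phi=1$.

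The products $f_i(f_j-x_j^e)$ vanish above $E$. By the Nullstellensatz on $\Pi'$ and Lemma~\ref{ldisc}, they are bounded on our component by some $\rho<1$, with $\rho<1/4$ if $v$ is infinite. Choose $i$ with $|f_i|=\phi$ and $j$ with $|x_j|=1$. We see that $\phi$ omits the interval $(\rho,1)$ if $v$ is finite, and the value $1/2$ if $v$ is infinite. The claim follows by connectedness.

\textsl{Conclusion.} At every place $\log|F(z')|_v\le\kappa_v$. At near places the claim and (\ref{eideal}) give $\log|F(z')|_v\le\kappa_v-m\lambda_v(z)$. By the product formula,
$$m\sum_{v\text{ near}}\lambda_v(z)\le O(kH)+\sum_v\kappa_v .$$
With Lemma~\ref{ldisc} this yields $\sum_{v\nmid\ell}\delta_v(P,Q)\ll H/\Lambda+\log2H+\sum_v\kappa_v$. Since $\log2H\ll H/\Lambda+\log\Lambda$, the proposition is proved.
\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{sth1}

Put
$$\eta=\frac\eps{10(c_1+1)},\qquad R=L^{5\eta},\qquad R'=\frac L{4\pi^2R},\qquad \Lambda=\lceil L^{9\eta}\rceil,\qquad H=\max\{h(P),\log^2L\},$$
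and let $L$ be large. We evaluate both sides of (\ref{erel}), separating the terms $\langle P,P\rangle$ from the others.

Since $P$ is not a CM point, the elements of $\OO$ which carry $\tau_Q$ to $\tau_P$ are the integer multiples of a single one. So $P$ occurs in $T(n)Q$ exactly when $n=a^2\nu(P,Q)$ with $a\ge1$, and then it occurs once. For any $\nu\ge1$,
$$0\le\frac{\zeta(2)}\nu-\sum_{a\ge1}\frac{e^{-a^2\nu/R}}{a^2\nu}\le\sum_{a\ge1}\min\{R^{-1},a^{-2}\}\ll R^{-1/2}.$$
By (\ref{ehyp}), the coefficient of $\langle P,P\rangle$ on the left of (\ref{erel}) thus exceeds the one on the right by at least
$$\zeta(2)L^{-\eta}-O(L^\eta R^{-1/2})\ge L^{-\eta}.$$

An isogeny of degree $m$ changes the Faltings height by at most $\frac12\log m$. So the points of $T(n)\Sigma$ and $T(n)w\Sigma$ have height $\ll H+\log n$. For $1\le Y\le L$, the degree bound in Proposition~\ref{phecke} gives
$$\#\Sigma\sum_n\frac{e^{-n/Y}}n\deg T(n)\,(H+\log n)\ll L^{2\eta}YH .$$
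By the upper bound of Proposition~\ref{pnt}, the remaining terms on the right of (\ref{erel}) add up to at most
$$O(L^{2\eta}R'H/V)=O(L^{-2\eta}H).$$
By its lower bound and Proposition~\ref{pmain}, the remaining terms on the left add up to at least
$$-O\bigl(L^{2\eta}R(H/\Lambda+\Lambda^{c_1})\bigr)=-O(L^{-2\eta}H+L^{7\eta}\Lambda^{c_1}).$$

Hence $\langle P,P\rangle\ll L^{-\eta}H+\Lambda^{c_1+1}$. The same two propositions give
$$\langle P,P\rangle\ge h(P)-O(H/\Lambda+\Lambda^{c_1}).$$
Therefore $h(P)\ll\Lambda^{c_1+1}\ll L^{9\eps/10}$, which proves the theorem. \qed

\section{Proof of Theorem~\ref{th2}}\label{sth2}

The lower bound for the height is the following result~\cite{MW}.

\begin{theorem}[Masser--W\"ustholz]\label{tmw}
There is an absolute constant $\kappa\ge1$ such that, for a principally polarized abelian surface $A$ over a number field of degree $m$, with Faltings height $h$, the discriminant of $\End(A_{\bar\Q})$ is $\ll\max\{m,h\}^\kappa$.
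\end{theorem}

We pass to squarefree level by the tree construction of Elkies~\cite{El}. Fix a non-CM surface with an action of a maximal order of $B$. For $q\nmid D$, the stable lattices in its rational $q$-adic Tate module, up to homothety, are the vertices of a $(q+1)$-regular tree $\mathcal T_q$. For $q\mid D$ there are two classes, and we let $\mathcal T_q$ be a single edge.

The only $B$-linear self-isogenies of the surface are scalars. So the points of $X_0^D(N)$ in its isogeny class correspond to families of oriented paths of length $v_q(DN)$ in the trees $\mathcal T_q$, equal to the base vertex for almost all $q$. The involution $w_q$ reverses the path at $q$. In squarefree level, $v_q(\nu(P,Q))$ depends only on the relative position of the two paths at $q$. It is $0$ exactly when they are equal, and it is $1$ for opposite orientations of an edge.

Take the isogeny class attached to an exceptional point of $X_0^D(N)^*$ with residue field $K$ of degree $d$. Its stabilizer $G\subset\gal(\bar\Q/\Q)$ acts on each tree with finite orbits, and fixes almost all the base vertices. It contains $\gal(\bar\Q/K)$, which preserves each of the given paths up to orientation.

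In each tree, $G$ fixes a vertex or the midpoint of an edge. An element which inverts an edge has no fixed point but its midpoint. So either $G$ fixes a vertex and inverts no edge, or it inverts exactly one edge, and preserves it.

\begin{proposition}\label{ptree}
Let $p\ge2d$ be a prime factor of $N$ whose path contains an edge not inverted by $G$. Let $M$ be the product of the primes $q\nmid Dp$ at which $G$ inverts an edge. Then $DMp\le(2d)^c$, with $c$ absolute.
\end{proposition}

\begin{proof}
Among the non-inverted edges of the path at $p$, let $e$ be one nearest to its midpoint, and orient it. Define $P\in X_0^D(Mp)$ by taking $e$ at $p$, the $G$-stable edge at each $q\mid DM$, and a fixed vertex elsewhere. We now write $L=DMp$. Let $W$ be generated by the $w_q$ with $q\mid DM$, and let $\Sigma$ be as in Theorem~\ref{th1}.

The edge $e$ has at most two conjugates over $K$. So $\Sigma$ consists of $s\le2d$ orbits of $W$. Put $\theta=\sum_{m\mid DM}1/m$. The orbit of $P$ contributes $\theta$ to $\sum1/\nu(P,Q)$.

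A point of $w\Sigma$ isogenous to $P$ has the same paths as $P$ away from $p$, up to orientation. At $p$ it has the reverse of $\sigma e$ for some $\sigma\in G$, and this is not $e$. So each $W$-orbit contributes at most $\theta/p$ to $\sum1/\nu(P,wQ)$. If $s<p$, the sum in (\ref{ehyp}) is therefore at least
$$\theta(1-s/p)\ge1/(2d+1).$$

Otherwise $s=p=2$ and $d=1$. Then $e$ and its conjugate share a vertex or are separated by one edge. The second $W$-orbit contributes $\gg1$ to $\sum1/\nu(P,Q)$, which we have not yet counted. In all cases the sum in (\ref{ehyp}) is $\gg1/d$.

Apply Theorem~\ref{th1} with $\eps=1/(2\kappa)$. Since $\#\Sigma\le2^\omega d$, its hypotheses hold if $L$ is large and $d\le L^{\eta/2}$. Then $h(P)\le L^\eps$. The polarized surface $A_P$ has a model over a field of degree $\ll\#\Sigma\le L^\eps$, and $\End(A_P)$ has reduced discriminant $L$. Theorem~\ref{tmw} gives $L\ll L^{1/2}$. Hence either $L$ is bounded or $L<d^{2/\eta}$.
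\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
The path at $p$ has at least two edges, so Proposition~\ref{ptree} applies. It bounds $D$, $p$, and all the primes at which $G$ inverts an edge. Any other prime factor of $N$ is either less than $2d$, or can itself be taken as the prime of that proposition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{th2} we may fix $D$ and the set of primes dividing $N$. Our point then lifts to a point of bounded degree on $X_0^D(N)$. This gives a point of bounded degree on the fixed curve $Y_3$ above $X_0^D(1)$, at which the $q$-adic Galois image has index $\gg_d q^{v_q(N)}$ in the generic image. The index is finite at non-CM points \cite{Se,Oh}. By Cadoret and Tamagawa \cite[Theorem~1.1]{CT}, for an abelian scheme over a curve it is bounded on the points of bounded degree where it is finite. So each $v_q(N)$ is bounded.
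\end{proof}

\section{Appendix: The N\'eron--Tate Pairing}

We prove Proposition~\ref{pnt}. The method is standard (compare \cite{Zh,Pa}), but we need uniformity in $D$ and $N$.

\paragraph{The Hodge bundle}
The dualizing sheaves of our models, twisted by the cusps, and the metric $\|d\tau\|=2\,\mathrm{Im}\,\tau$ define a metrized bundle $\bar\LL$ on $X$. We have
\begin{equation}\label{ehodge}
h_{\bar\LL}(P)=h(P)+O(\log L),\qquad \bar\LL^2=O(V\log L).
\end{equation}
For $N=1$ the first formula holds because the Kodaira--Spencer map identifies the square of the Faltings bundle with $D\LL^2$ \cite[Theorem~1.1 and \S5]{Y1}. The second follows from the formula of Bost, K\"uhn and Kudla--Rapoport--Yang \cite[Theorem~1.1]{Y2}:
$$\frac{\bar\LL^2}{2V}=-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12+\sum_{q\mid D}\frac{3q-1}{4(q-1)}\log q .$$
In general, $\LL$ differs from the pullback of the bundle of level $1$ by the sum of the inseparable components above $N$. This divisor lies between $0$ and $\mathrm{div}(N)$, and both bundles are nef on the fibers. So heights change by $O(\log N)$ and the self-intersection by $O(V\log N)$. The two abelian surfaces involved are related by an isogeny of degree $N$, and (\ref{ehodge}) follows.

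\paragraph{The cusps}
For each place $v$ fix $\ell$ prime to $v$. If $P$ lies in the disc of a cusp of $X_\ell$ with Tate parameter $x$, put $\sigma_v(P)=-\log|x(P)|_v$. For infinite $v$ the disc is $|x|<e^{-2\pi}$. Otherwise put $\sigma_v(P)=0$, which is always the case if $D>1$.

At a cusp of $X_0^1(N)$, the functions $j$ and $j\circ w$ have poles whose orders have product $N$. One of these orders is at least $\sqrt N$. Hence
\begin{equation}\label{ecusp}
\sum_v\sigma_v(P)\ll1+H/\sqrt L .
\end{equation}

\paragraph{Green functions}
The normalized curvature of $\bar\LL$ on $X_\ell$ is the hyperbolic probability measure if $v$ is infinite, and the uniform measure on the vertices of the dual graph otherwise. Let $G_v$ be the Green function of this measure, with mean zero and singularity $-\log|t|$. Put $\epsilon_v=1$ for $v\mid\infty$, $\epsilon_v=\log q$ for $v\mid q\mid L$, and $\epsilon_v=0$ otherwise.

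\begin{lemma}\label{lgreen}
For distinct $P,Q\in Y_\ell(\C_v)$, with $\sigma=\sigma_v(P)+\sigma_v(Q)$, we have
$$-O\Bigl(\frac{\epsilon_v\log L+\sigma}V\Bigr)\le G_v(P,Q)\le\delta_v(P,Q)+O(\epsilon_v+\sigma).$$
\end{lemma}

\begin{proof}
Let $v\mid q$ be finite. Then $G_v-\delta_v$ is the Green function of the skeleton, with rays to the cusps attached, at the retractions of $P$ and $Q$. It is a convex combination of values $g$ at pairs of vertices, plus a term between $0$ and $\epsilon_v+\sigma$ if the retractions lie on the same edge or ray. For $q\nmid L$ we have $g=0$.

For $q\mid L$ the graph is $k$-regular with $m$ vertices, and $km\asymp V$. The non-zero eigenvalues of its normalized Laplacian are at least $\lambda=1-2\sqrt2/3$. This is clear for $q\mid N$, and is the Ramanujan bound in weight $2$ for $q\mid D$. The heat kernel satisfies $p_t\ge0$ and $|p_t-1/m|\le e^{-\lambda t}$, and
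$$g=\frac{\log q}k\int_0^\infty\Bigl(p_t-\frac1m\Bigr)dt .$$
So $g\ll\log q$. Splitting the integral at $t=\lambda^{-1}\log m$ gives $g\ge-O(\log q\log L/V)$.

Let $v$ be infinite, and let $m\asymp V$ be the area. Then $G_v=2\pi\int_0^\infty(p_t-1/m)\,dt$. Traces are integers, so the lengths of closed geodesics are bounded below. Hence a ball of radius $\rho$ contains $O(e^\rho(1+\sigma))$ lifts of $P$ or of $Q$. The eigenvalue bound $3/16$ of Selberg and Jacquet--Langlands then gives
$$|p_t(P,Q)-1/m|\ll(1+\sigma)e^{-3t/16}\qquad(t\ge1).$$
The lower bound follows as before.

For the upper bound it remains to treat $2\pi\int_0^1p_t\,dt$. This is the sum of $\log^+(1/\rho)+O(e^{-3\rho})$ over the distances $\rho$ from one lift of $P$ to all the lifts of $Q$. The nearest lift gives $\delta_v+O(1)$. The others give $O(1+\sigma)$, because close lifts occur only near a cusp, where they are spaced $\asymp1/\sigma$ apart on a horocycle.
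\end{proof}

\begin{proof}[Proof of Proposition~\ref{pnt}]
For points of $X$ put $G_v(P,Q)=\sum_\gamma G_v(P',\gamma Q')$, where $P',Q'$ are lifts and $\gamma$ runs over $\gal(X_\ell/X)$. For $P\ne Q$, the Faltings--Hriljac formula reads
\begin{equation}\label{efh}
\langle P,Q\rangle=\frac{h_{\bar\LL}(P)+h_{\bar\LL}(Q)}V-\frac{\bar\LL^2}{V^2}-\sum_vG_v(P,Q).
\end{equation}
Indeed, the $G_v$ compute N\'eron's local symbols, so $\langle P,Q\rangle+\sum_vG_v(P,Q)$ has the form $\varphi(P)+\varphi(Q)$. One identifies $\varphi$ by taking for $Q$ the divisor of a rational section of a power of $\LL$, chosen away from the cusps. This argument also covers the logarithmically singular metric which occurs for $D=1$. The two bounds for $P\ne Q$ now follow from (\ref{ehodge}), (\ref{ecusp}) and Lemma~\ref{lgreen}.

For $P=Q$, note that $X_\ell\to X$ is \'etale at $P'$, as $P$ is exceptional. At an infinite place let $t$ be the coordinate of the uniformizing unit disc centered at $P'$. Then $dt$ has norm $1$ in $\bar\LL$ at every place. By adjunction, (\ref{efh}) remains true if we replace $G_v(P',P')$ by
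$$\lim_{Q'\to P'}\bigl(G_v(P',Q')+\log|t(Q')|_v\bigr)$$
and add $h_{\bar\LL}(P)$ to the right side. By Lemma~\ref{lgreen} this limit is at most $O(\epsilon_v+\sigma_v(P))$. The terms with $\gamma\ne1$ are bounded as before. Hence $\langle P,P\rangle\ge h(P)-O(\mathcal E)$.
\end{proof}

\end{document}
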